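# Uniqueness of positive solutions of $(-\Delta)^s u+\lambda u=u^p$ in $\mathbb R^N$ and in balls

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $(-\Delta)^su+u=u^p$ has exactly one positive solution in $H^s(\mathbb R^N)$, up to translation, for every $N\ge1$, every $s\in(0,1)$ and every subcritical $p>1$. This is the fractional analogue of Kwong's theorem. It removes the Morse index hypothesis from the theorem of Frank, Lenzmann and Silvestre. We also prove uniqueness for the Dirichlet problem in a ball, for all subcritical exponents and for the critical Brezis–Nirenberg problem.

## 1. Introduction

Let $N\ge1$ and $0<s<1$, and let $A=(-\Delta)^s$ have symbol $|\xi|^{2s}$. Let $\Omega$ be $\mathbb R^N$ or the unit ball $B$, and put $X=\{v\in H^s(\mathbb R^N): v=0\text{ outside }\Omega\}$. We study weak solutions of

$$Au+\lambda u=u^p\ \text{ in }\Omega,\qquad u>0\ \text{ in }\Omega,\qquad u\in X. \tag{P}$$

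Put $p_*=\frac{N+2s}{N-2s}$ if $N>2s$, and $p_*=\infty$ otherwise. Let $\lambda_1$ be the first Dirichlet eigenvalue of $A$ in $B$. We consider three cases.

- **(W)** $\Omega=\mathbb R^N$, $\lambda>0$, $1<p<p_*$.
- **(B)** $\Omega=B$, $\lambda>-\lambda_1$, $1<p<p_*$.
- **(C)** $\Omega=B$, $\lambda>-\lambda_1$, $N>2s$, $p=p_*$.

Moving planes show that solutions are radial and decreasing; see Felmer–Wang [11] and [10, 14, 16]. For $s=1$, symmetry reduces (P) to an ODE, and this leads to the uniqueness theorems of Gidas–Ni–Nirenberg [15] and Kwong [19]. For $s<1$ there is no such reduction, and the step from symmetry to uniqueness has remained open.

### Previously known results

*Ground states.* Frank–Lenzmann [13] and Frank–Lenzmann–Silvestre [14] proved uniqueness in case (W) among solutions of Morse index one. In the ball, uniqueness of ground states is due to Fall–Weth [9] for $\lambda\ge0$ and to DelaTorre–Parini [4] for $\lambda=0$. These results do not exclude positive solutions of higher index.

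*All positive solutions, $N=1$.* Amick–Toland [1] treated $s=\frac12$, $p=2$ on the line. Fall–Weth [8] treated $p=2$ with $\lambda>0$, and the interval with $\lambda=0$. Jiang–Zeng–Zhou [17] recently treated the line for $s\ge\frac13$ and $p\le\frac{1+s}{1-s}$ (with $p<3$ if $s=\frac12$), and smaller ranges of $p$ for $\frac15\le s<\frac13$.

*All positive solutions, $N\ge2$.* The known results are perturbative. In the ball they cover $s$ near $1$ or $p$ near $1$ (Dieb–Ianni–Saldaña [6]), and $\lambda=0$ with $p$ near $p_*$ (De Marchis–Ianni–Saldaña [5]). The general problem is discussed as open in [5, 8, 17].

### New results

**Theorem 1.** *Let $N\ge1$ and $0<s<1$.*

1. *In case (W), problem (P) has exactly one solution up to translation.*
2. *In case (B), it has exactly one solution.*
3. *In case (C), it has at most one solution.*

Equip $X$ with the scalar product $\langle v,z\rangle=\int A^{1/2}v\,A^{1/2}z+\lambda\int vz$. Its norm $\|\cdot\|$ is equivalent to the $H^s$ norm. Let $X_{\rm rad}$ be the radial subspace. Theorem 1 follows from a spectral gap that holds at every solution.

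**Theorem 2.** *In each of the three cases, every radial solution $u$ of (P) satisfies*

$$\mu:=\inf\Big\{\frac{\|v\|^2}{\int u^{p-1}v^2}\ :\ 0\ne v\in X_{\rm rad},\ \int u^pv=0\Big\}>p .$$

**Corollary 3.** *In cases (W) and (B), the linearization $A+\lambda-pu^{p-1}$ has Morse index one. Its kernel is spanned by $\partial_1u,\dots,\partial_Nu$ in case (W), and is trivial in case (B).*

Indeed, the linearized quadratic form splits over $\mathbb Ru$, $X_{\rm rad}\cap u^\perp$ and $X_{\rm rad}^\perp$. It is negative on the first space and, by Theorem 2, positive definite on the second. On the third it is nonnegative with the stated kernel, by [8, Theorem 1.1].

### Method

We use the cone $\mathcal C$ of radial functions $v$ for which

$$r\longmapsto \int_{B_r}v\Big/\int_{B_r}u$$

is nonincreasing. Section 3 shows that $\mathcal C$ contains an eigenfunction $w$ for $\mu$. Section 4 shows that it contains $x\cdot\nabla u$. A Chebyshev inequality on $\mathcal C$ then gives $\int u^{p-1}w\,x\cdot\nabla u\ge0$, and the scaling identity yields $\mu>p$. Uniqueness follows by connectedness.

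Several ingredients have antecedents. Testing against $x\cdot\nabla u$ is standard [13, 14, 19]. The passage from dimension $N$ to $N+2$ is a form of Bochner's relation. Proposition 8 is an analytic version of stochastic monotonicity for Markov chains [18]. Monotonicity-preserving operators are combined with scaling identities for the Choquard equation in [23]. Positive series for radial kernels are used in the uniqueness proofs of [3, 17]. The iteration in Section 6 is a normalized form of Petviashvili's [20].

## 2. Preliminaries

Let $Gf\in X$ be defined by $\langle Gf,z\rangle=\int fz$ for all $z\in X$. Testing with negative parts shows that $G$ preserves nonnegativity. We use the following known facts.

**(F1)** A nonnegative nonzero weak solution $u\in X$ of the equation in (P) is bounded, continuous on $\mathbb R^N$, and positive and smooth in $\Omega$. After a translation in case (W), it is radial and strictly decreasing in $\Omega$. In case (W), $u\le C(1+|x|)^{-N-2s}$. See [14, Proposition 3.1] for the whole space and [8, Lemma 2.1], [11, 16] for the ball. For boundedness when $p=p_*$, see [2].

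**(F2)** Let $v\in X$ solve $Av=av+f$ in $\Omega$, with $a\in L^\infty$ and $f\in L^2\cap L^\infty$. Then $v$ is bounded, satisfies the interior Schauder estimates, and is smooth in $\Omega$ if $a$ and $f$ are. In the ball, $v\in C^s(\mathbb R^N)$, and $G$ is compact on $C_0(B)$. See [14, 21].

**(F3)** In case (W), $Gf=K*f$, where $K$ is positive and radially decreasing. Moreover, $K\in L^1\cap L^\gamma$ for some $\gamma>1$, $\int K=1/\lambda$, and $|x|^{N+2s}K(x)$ has a finite positive limit at infinity [14, Lemma C.1].

**(F4)** Let $\Omega=B$ and $\delta=1-|x|$. Call $v\in X\cap C^s(\mathbb R^N)$ *admissible* if $Av|_B$ is Hölder continuous on $\overline B$ and

$$[v]_{C^\beta(\{\delta\ge d\})}\le C_\beta\, d^{s-\beta}\qquad(0<d<1,\ \ s\le\beta<1+2s). \tag{2.1}$$

Solutions of (P) are admissible. If $v,z$ are admissible, then $v/\delta^s$ and $z/\delta^s$ are continuous on $\overline B$, and

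$$\int_B\big[(x\cdot\nabla v)Az+(x\cdot\nabla z)Av\big]=(2s-N)\int_B zAv-\Gamma(1+s)^2\int_{\partial B}\frac v{\delta^s}\frac z{\delta^s}. \tag{2.2}$$

This is the polarized Pohozaev identity of Ros-Oton and Serra [22, Theorem 1.4, Proposition 1.6, Remark 1.8]. By Hopf's lemma [7], $u/\delta^s>0$ on $\partial B$ for solutions of (P).

### Notation

Through Section 5, fix a radial solution $u$. Let $\rho\in\{1,\infty\}$ be the radius of $\Omega$. We identify radial functions with their profiles and set

$$V=u^{p-1},\qquad Z=x\cdot\nabla u,\qquad \varepsilon=2s-N\frac{p-1}{p+1}\ge0,$$

$$M_f(r)=\int_0^rf(t)t^{N-1}dt,\qquad \bar f(r)=r^{-N}M_f(r).$$

The functions $V$ and $Z$ are zero outside $\Omega$.

Write $A_n$ for the fractional Laplacian in $\mathbb R^n$, with kernel $C_{n,s}|x-z|^{-n-2s}$. Its radial kernel

$$k_n(r,t)=C_{n,s}\int_{S^{n-1}}|re_1-t\omega|^{-n-2s}d\omega$$

is symmetric in $r$ and $t$. The classical hypergeometric formula for spherical means gives, for $0\le r<t$,

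$$k_n(r,t)=\sum_{j\ge0}\kappa_{n,j}\,r^{2j}t^{-n-2s-2j},\qquad 
\kappa_{n,j}=C_{n,s}|S^{n-1}|\frac{(\frac n2+s)_j(1+s)_j}{(\frac n2)_j\,j!}>0. \tag{2.3}$$

Only the positivity of the coefficients will matter.

**Lemma 4.** *We have $Z\in L^1(\mathbb R^N)$, $\int Z=-N\int u$, and*

$$(A+\lambda)Z=pVZ+2s(u^p-\lambda u)\quad\text{pointwise in }\Omega. \tag{2.4}$$

*In case (W), $Z\in H^{2s}$, and $Z$ is the convolution of $K$ with the right side of (2.4). Finally,*

$$\varepsilon\int u^{p+1}-2s\lambda\int u^2=\begin{cases}0,&\Omega=\mathbb R^N,\\ \Gamma(1+s)^2\int_{\partial B}(u/\delta^s)^2,&\Omega=B.\end{cases} \tag{2.5}$$

*Proof.* The profile of $u$ is continuous, monotone and smooth away from $r=\rho$, so it is locally absolutely continuous. Since $Z\le0$ and $M_Z=r^Nu-NM_u$, the first two claims follow.

The identity $A(x\cdot\nabla u)=x\cdot\nabla Au+2sAu$ gives (2.4) in distributions. It holds pointwise because $Z$ is integrable and smooth in $\Omega$.

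In case (W), the Fourier transform gives the convolution formula. Finitely many applications of Young's inequality then give $Z\in L^2$, and hence $Z\in H^{2s}$. Pairing (2.4) with $u$ and using $\int u^pZ=-\frac N{p+1}\int u^{p+1}$ gives (2.5). In the ball, (2.5) is (2.2) with $v=z=u$. ∎

**Lemma 5.** *Let $v\in X_{\rm rad}$ be bounded and smooth in $\Omega$, with $v\in C^s(\mathbb R^N)$ if $\Omega=B$. Suppose that $Av=g$ in $\Omega$, where $g\in C(\overline\Omega)$. Then $\bar v\in C^{1,s}_{\rm loc}(\mathbb R^{N+2})$, and*

$$A_{N+2}\bar v(r)=\bar g(r)\qquad\text{for every finite }r\in[0,\rho].$$

*Proof.* The function $\bar v(r)=\int_0^1v(rt)t^{N-1}dt$ is bounded, and it is smooth near the origin. Elsewhere it is locally $C^{1,s}$, because $r\bar v'=v-N\bar v$. Since $1+s>2s$, the function $A_{N+2}\bar v$ is defined pointwise and is continuous on $\mathbb R^{N+2}$. It therefore suffices to prove the identity in distributions on $\{r<\rho\}$.

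Let $D=-r^{-1}\partial_r$. On radial functions, $D\Delta_N=\Delta_{N+2}D$. Thus $D$ intertwines the heat semigroups, and by subordination $DA_N=A_{N+2}D$ on radial test functions.

Let $\chi$ be a radial test function supported in $\{r<\rho\}$. Then $\varphi(r)=\int_r^\infty t\chi(t)\,dt$ is also one, and $D\varphi=\chi$. Integrating by parts,

$$\int_0^\infty\bar v\,(A_{N+2}\chi)\,r^{N+1}dr=-\int_0^\infty M_v\,(A_N\varphi)'\,dr=\int_0^\infty v\,(A_N\varphi)\,r^{N-1}dr .$$

The boundary term vanishes because $A_N\varphi=O(r^{-N-2s})$. The last integral equals $\int g\varphi\, r^{N-1}dr=\int\bar g\chi\, r^{N+1}dr$. ∎

## 3. An invariant cone

For radial $v\in C(\Omega)$, put $\Psi_v=M_v/M_u$. Let $\mathcal C$ be the set of such $v$ for which $\Psi_v$ is nonincreasing on $(0,\rho)$. This is a convex cone containing $\pm u$. Since

$$\Psi_v'=\frac{M_u'}{M_u}\Big(\frac vu-\Psi_v\Big),$$

we have $v\in\mathcal C$ if and only if $v/u\le\Psi_v$. In particular, $v\in\mathcal C$ whenever $v/u$ is nonincreasing.

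**Lemma 6.** *Let $v\in\mathcal C$, and let $g\in C^1([0,\rho))$ be positive and nonincreasing. Then*

$$\frac vu\le\Psi_v\le\frac{M_{gv}}{M_{gu}}\quad\text{on }(0,\rho),$$

*and $M_{gv}/M_{gu}$ is nonincreasing.*

*Proof.* Fix $r$ and put $\phi=v-\Psi_v(r)u$. Then $M_\phi\ge0$ on $[0,r]$, so

$$M_{g\phi}(r)=g(r)M_\phi(r)-\int_0^rg'M_\phi\,dt\ge0.$$

This is the second inequality. The derivative of $M_{gv}/M_{gu}$ has the sign of $v/u-M_{gv}/M_{gu}$, which is nonpositive. ∎

**Lemma 7 (Chebyshev inequality).** *Let $v,z\in\mathcal C$, with $v$ bounded, $z$ integrable and $\int u^pv=0$. Then $\int Vvz\ge0$.*

*Proof.* Put $m=M_{u^{p+1}}$, $a=M_{u^pv}/m$ and $b=M_{u^pz}/m$. Direct differentiation gives

$$(M_{Vvz}-mab)'=m'\Big(\frac vu-a\Big)\Big(\frac zu-b\Big).$$

Both brackets are nonpositive, by Lemma 6 with $g=u^p$. Integrate over $(0,\rho)$ and use $a(\rho)=0$. ∎

Define $Pv=G(Vv)$. Then $Pu=u$ and $\langle Pv,z\rangle=\int Vvz$. Since $V$ is bounded and vanishes at infinity, $P$ is compact, self-adjoint and nonnegative on $X_{\rm rad}$. Its largest eigenvalue on $u^\perp=\{v\in X_{\rm rad}:\int u^pv=0\}$ is $1/\mu$.

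Let $\mathcal D$ be the set of $v\in X_{\rm rad}\cap C^\infty(\Omega)$ with $|v|\le Cu$ for some $C$. By (F2) and the positivity of $G$, we have $P\mathcal D\subset\mathcal D$.

**Proposition 8.** *$P$ maps $\mathcal C\cap\mathcal D$ into itself.*

*Proof.* Let $v\in\mathcal C\cap\mathcal D$. Put $z=Pv$, $\Psi=\Psi_z=\bar z/\bar u$ and $F=M_{Vv}/M_{u^p}$. By Lemma 6 with $g=V$, the function $F$ is nonincreasing. Both $\Psi$ and $F$ extend continuously to $[0,\infty]$. In the ball they are constant on $[1,\infty]$.

By Lemma 5, for finite $r\le\rho$,

$$(A_{N+2}+\lambda)\bar z=F\,\overline{u^p},\qquad (A_{N+2}+\lambda)\bar u=\overline{u^p}.$$

Multiply the second equation by $\Psi(r)$ and subtract the first. The terms containing $\lambda$ cancel. At every finite $r\le\rho$ with $\Psi'(r)=0$ we obtain

$$\Psi(r)-F(r)=\int_0^\infty q(r,t)\big(\Psi(t)-\Psi(r)\big)dt,\qquad q(r,t)=\frac{k_{N+2}(r,t)\,t^{N+1}\bar u(t)}{\overline{u^p}(r)}. \tag{3.1}$$

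At such points the integral converges absolutely, because $\Psi$ is bounded and locally $C^{1,s}$ in $\mathbb R^{N+2}$.

The key property of the kernel is that

$$r\mapsto q(r,t)\ \text{ is nondecreasing on }[0,t)\text{ and nonincreasing on }(t,\infty). \tag{3.2}$$

For $r<t$, this holds because $k_{N+2}(r,t)$ increases by (2.3), while $\overline{u^p}$ decreases. For $r>t$, it holds because $r^Nk_{N+2}(r,t)$ decreases by (2.3), while $r^N\overline{u^p}=M_{u^p}$ is nondecreasing.

Suppose that $\Psi$ is not nonincreasing. Then $\Psi(b)-\Psi(a)$ has a positive maximum over $0\le a\le b\le\rho$, attained at some $a<b$. Maximality implies

$$\Psi\ge\Psi(a)\ \text{ on }[0,b],\qquad \Psi\le\Psi(b)\ \text{ on }[a,\infty]. \tag{3.3}$$

Hence $\Psi'(a)=0$ (by symmetry if $a=0$), and $\Psi'(b)=0$ if $b$ is finite.

*Case $b=\infty$.* Here $\Omega=\mathbb R^N$. By (F3), $\lambda\int z=\int Vv$ and $\lambda\int u=\int u^p$, so $\Psi(\infty)=F(\infty)$. Now (3.1) and (3.3) give

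$$\Psi(a)\ge F(a)\ge F(\infty)=\Psi(b),$$

a contradiction.

*Case $b<\infty$.* We claim that, for $t\ne a,b$,

$$q(b,t)\big(\Psi(t)-\Psi(b)\big)\le q(a,t)\big(\Psi(t)-\Psi(a)\big).$$

This follows from (3.2), (3.3) and $\Psi(a)<\Psi(b)$:

- If $a<t<b$, the left side is nonpositive and the right side is nonnegative.
- If $t<a$, then $q(b,t)\le q(a,t)$ and $\Psi(t)-\Psi(a)\ge0$.
- If $t>b$, then $q(b,t)\ge q(a,t)$ and $\Psi(t)-\Psi(b)\le0$.

Integrating in $t$ and using (3.1) gives $\Psi(b)-\Psi(a)\le F(b)-F(a)\le0$. This is again a contradiction. ∎

**Corollary 9.** *There is a nonzero bounded $w\in\mathcal C\cap X_{\rm rad}$ with*

$$(A+\lambda)w=\mu Vw\ \text{ in }\Omega,\qquad \int u^pw=0. \tag{3.4}$$

*Proof.* Let $w_0\in X_{\rm rad}$ be any nonzero solution of (3.4). There is a smooth, radial, nonincreasing, compactly supported $\eta$ with

$$\langle u\eta,w_0\rangle=\mu\int u^pw_0\,\eta\ne0.$$

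Otherwise, approximating indicator functions of balls would give $M_{u^pw_0}\equiv0$.

Subtracting a multiple of $u$ from $u\eta$ gives $v\in\mathcal C\cap\mathcal D\cap u^\perp$ with $\langle v,w_0\rangle\neq0$. By the spectral theorem, $\mu^nP^nv$ converges in $X$ to a nonzero solution $w$ of (3.4). By (F2), $w$ is bounded and smooth in $\Omega$. By Proposition 8, $\Psi_w$ is a pointwise limit of nonincreasing functions. ∎

## 4. The generator of dilations lies in the cone

**Proposition 10.** *We have $Z\in\mathcal C$. Equivalently, $\log\int_{B_r}u$ is a concave function of $\log r$.*

Put

$$h=-\frac{ru'}u\ge0,\qquad \tilde h=-\Psi_Z=\frac{M_{uh}}{M_u}=N-\frac{r^Nu}{M_u}<N .$$

We must show that $h\ge\tilde h$ on $(0,\rho)$. For a constant $c$, the function $y=-Z-cu$ equals $(h-c)u$ in $\Omega$. By (2.4),

$$(A+\lambda)y=pVy-\big(2s-(p-1)c\big)u^p+2s\lambda u\quad\text{in }\Omega. \tag{4.1}$$

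We first control $h$ at the endpoints.

**Lemma 11.**

1. *For small $r>0$, $h(r)>\tilde h(r)$.*
2. *In the ball, $h(r)\to\infty$ as $r\to1$.*
3. *In case (W), if $c<N$ and $h\ge c$ for all large $r$, then $\liminf_{r\to\infty}h>c$.*

*Proof.* (1) We claim that $u''(0)<0$. Otherwise $v=u(0)-u\ge0$ vanishes to fourth order at the origin, and the equation gives $\Delta(Au)(0)=0$. On the other hand,

$$\Delta(Au)(0)=C_{N,s}\int v(x)\,\Delta|x|^{-N-2s}dx=C_{N,s}(N+2s)(2+2s)\int \frac{v(x)}{|x|^{N+2s+2}}dx>0 .$$

To justify the first equality, split $v$ with a smooth cutoff near $0$. For the compactly supported smooth part, commute $\Delta$ with $A$ and integrate by parts. The boundary terms on $\partial B_d$ are $O(d^{2-2s})$. For the other part, differentiate under the integral.

This proves the claim. Hence $h=\gamma r^2+O(r^4)$ with $\gamma>0$, and $\tilde h=\frac N{N+2}\gamma r^2+O(r^4)$.

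(2) Let $\ell>0$ be the boundary value of $u/\delta^s$. As $d\to0$, the functions $t\mapsto d^{-s}u(1-dt)$ converge uniformly to $\ell t^s$ on $[\frac12,2]$. They are bounded in $C^{1,s}$ by (2.1), so they converge in $C^1$. Therefore

$$(1-r)h(r)\to s\qquad(r\to1). \tag{4.2}$$

(3) Let $g$ be the right side of (4.1). By Lemma 4, $g\in L^1$, $y=K*g$, and

$$\int g=\lambda\int y=\lambda(N-c)\int u>0.$$

For large $r$ we have $y\ge0$. Since $V\to0$ and $\lambda>0$, we also have $g\ge0$ for large $r$. Choose $L$ so that $g\ge0$ outside $B_L$ and $\int_{B_L}g>0$. Then $y\ge K*(g\mathbf 1_{B_L})$, and (F3) gives $\liminf r^{N+2s}y>0$. The claim follows from $h-c=y/u$ and $u\le Cr^{-N-2s}$. ∎

The next lemma is where the condition $\varepsilon\ge0$, that is $p\le p_*$, enters. Put

$$\sigma=\varepsilon V-2s\lambda,\qquad R=M_{\sigma u^2}.$$

**Lemma 12.** *For $0<r<\rho$, we have $R(r)\ge\sigma(r)_+\,u(r)M_u(r)$.*

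*Proof.* The function $\sigma$ is nonincreasing. If $\sigma(r)\ge0$, then $\sigma u\ge\sigma(r)u(r)$ on $[0,r]$, which gives the claim. If $\sigma(r)<0$, then $R$ decreases on $[r,\rho)$, and $R(r)\ge R(\rho)\ge0$ by (2.5). ∎

**Proof of Proposition 10.** Suppose that $E=\{r\in(0,\rho):h(r)<\tilde h(r)\}$ is nonempty. Put

$$c=\inf_Eh\in[0,N),\qquad y=-Z-cu,\qquad S=M_y=(\tilde h-c)M_u .$$

*Step 1: a contact point.* If $t<\rho$ and $S(t)>0$, then $y(t)\ge0$. Indeed, either $t\in E$ and $h(t)\ge c$, or $h(t)\ge\tilde h(t)>c$. Since $S'=t^{N-1}y$, it follows that

$$S(t)>0\quad\Longrightarrow\quad y\ge0\text{ and }S\text{ is nondecreasing on }[t,\rho). \tag{4.3}$$

We have $S>0$ on $E$, so $y\ge0$ near $\rho$. Parts (2) and (3) of Lemma 11 now give $\liminf_{t\to\rho}h(t)>c$. Together with part (1), this shows that a minimizing sequence for $h$ in $E$ accumulates at some $r\in(0,\rho)$. Fix this $r$. By continuity and (4.3),

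$$y(r)=0,\qquad y\ge0\text{ on }[r,\rho),\qquad S(r)\ge0,\qquad S\le S(r)\text{ on }[0,r]. \tag{4.4}$$

For the last assertion, either $S(t)\le0$, or (4.3) applies at $t$. We also know that $y>0$ near $\rho$.

Now $S'(r)=0$, with $S\le S(r)$ to the left of $r$ and $S\ge S(r)$ to the right. Hence $S''(r)=0$, that is, $y'(r)=0$.

*Step 2: moments.* Put $U=u(r)$. For $j\ge0$, define

$$a_j=\int_0^1u(rt)\,t^{N-1+2j}dt,\qquad b_j=\int_1^\infty u(rt)\,t^{-1-2s-2j}dt,$$

$$\alpha_j=\int_0^1y(rt)\,t^{N-1+2j}dt,\qquad \beta_j=\int_1^\infty y(rt)\,t^{-1-2s-2j}dt .$$

By Step 1, $\beta_j>0$ and $\alpha_0=r^{-N}S(r)\ge0$. For $j\ge1$, (4.4) gives

$$\alpha_j=2j\,r^{-N}\int_0^1\big(S(r)-S(rt)\big)t^{2j-1}dt\ge0 .$$

Since $y(rt)=-t\frac d{dt}u(rt)-cu(rt)$, integration by parts yields

$$(N+2j-c)\,a_j=U+\alpha_j,\qquad \beta_j=U-(2s+2j+c)\,b_j\le U. \tag{4.5}$$

Consequently,

$$a_j\beta_j-\alpha_jb_j\le\frac{(U+\alpha_j)\beta_j}{N+2j-c}\le\frac{U}{N-c}\,(\alpha_j+\beta_j), \tag{4.6}$$

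and the last inequality is strict for $j\ge1$.

*Step 3: the equation at $r$.* Write $\kappa_j=\kappa_{N,j}$. Since $y(r)=y'(r)=0$, the integral defining $Ay(r)$ converges absolutely. By (2.3),

$$-Ay(r)=\int_0^\infty y(t)k_N(r,t)t^{N-1}dt=r^{-2s}\sum_j\kappa_j(\alpha_j+\beta_j).$$

Thus (4.1) gives

$$r^{-2s}\sum_j\kappa_j(\alpha_j+\beta_j)=\big(2s-(p-1)c\big)U^p-2s\lambda U. \tag{4.7}$$

*Step 4: a Pohozaev identity on $B_r$.* We have

$$\int_{B_r}(yAu-uAy)=C_{N,s}\int_{B_r}\int_{\mathbb R^N\setminus B_r}\frac{u(x)y(z)-y(x)u(z)}{|x-z|^{N+2s}}\,dz\,dx. \tag{4.8}$$

To see this, truncate the kernel to $|x-z|>d$. The contribution of $B_r\times B_r$ vanishes by antisymmetry. Both $u$ and $y$ are integrable and smooth near $\overline{B_r}$, so the truncated operators converge uniformly on $\overline{B_r}$ as $d\to0$. The right side of (4.8) converges absolutely: the numerator is $O(|x-z|)$ near the diagonal, so the inner integral of the absolute value is $O((r-|x|)^{-s})$.

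By (P) and (4.1),

$$yAu-uAy=(p-1)u^pZ+2su^{p+1}-2s\lambda u^2 .$$

Integrate this over $B_r$, and expand the right side of (4.8) using (2.3). After division by $|S^{N-1}|r^N$, we get

$$\frac{p-1}{p+1}U^{p+1}+r^{-N}R(r)=r^{-2s}\sum_j\kappa_j(a_j\beta_j-\alpha_jb_j). \tag{4.9}$$

*Step 5: contradiction.* Let $I$ be $N-c$ times the left side of (4.9). By (4.6), (4.7) and (4.9),

$$I<\big(2s-(p-1)c\big)U^{p+1}-2s\lambda U^2 .$$

On the other hand, (4.5) gives $(N-c)a_0\ge U$. By Lemma 12,

$$(N-c)\,r^{-N}R(r)\ge(N-c)\,\sigma(r)_+Ua_0\ge\sigma(r)U^2=\varepsilon U^{p+1}-2s\lambda U^2 .$$

Since $N\frac{p-1}{p+1}+\varepsilon=2s$, this implies

$$I\ge\Big(2s-\frac{p-1}{p+1}\,c\Big)U^{p+1}-2s\lambda U^2 .$$

The two bounds for $I$ are incompatible, because $c\ge0$. Hence $E$ is empty. ∎

## 5. Proof of Theorem 2

Let $w$ be given by Corollary 9. By Proposition 10 and Lemma 7, $\int VwZ\ge0$. It therefore suffices to prove

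$$(\mu-p)\int VwZ>0. \tag{5.1}$$

We first show that

$$\int uw<0. \tag{5.2}$$

Put $W=M_{u^pw}$. By Lemma 6, $W/M_{u^{p+1}}$ is nonincreasing, and it tends to $0$ at $\rho$. Thus $W\ge0$, and $W\not\equiv0$ because $w\neq0$. Integration by parts gives

$$M_{uw}(r)=\frac{W(r)}{V(r)}-\int_0^rW\,\Big(\frac1V\Big)'dt .$$

Since $W(r)=-\int_r^\rho Vuw\,t^{N-1}dt$, we have $W(r)/V(r)\le\int_r^\rho u|w|\,t^{N-1}dt\to0$ as $r\to\rho$. As $1/V$ is strictly increasing, (5.2) follows.

**The whole space.** Test (2.4) with $w$ and (3.4) with $Z$. This gives

$$(\mu-p)\int VwZ=-2s\lambda\int uw,$$

which is positive by (5.2).

**The ball.** We check that $w$ is admissible. By (F2), $w\in C^s(\mathbb R^N)$, so $Aw=(\mu V-\lambda)w$ is Hölder continuous on $\overline B$. By (4.2), $|\nabla V|\le C/\delta$. For $x_0\in B$ and $d=\delta(x_0)/2$, the function $\xi\mapsto d^{-s}w(x_0+d\xi)$ is bounded by $C(1+|\xi|)^s$. In the unit ball it solves a linear equation whose potential is bounded and Lipschitz, uniformly in $x_0$. The interior Schauder estimates give (2.1).

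Let $\theta=\lim_{r\to1}w/u$, which exists by (F4). Apply (2.2) to $u$ and $w$. Since $\int u^pw=0$, integration by parts shows that its left side equals $(\mu-p)\int VwZ+N\lambda\int uw$. Also $\int wAu=-\lambda\int uw$. Hence

$$(\mu-p)\int VwZ=-2s\lambda\int uw-\theta\,\Gamma(1+s)^2\int_{\partial B}\Big(\frac u{\delta^s}\Big)^2. \tag{5.3}$$

Put $\phi=w-\theta u$. Letting $r\to1$ in $w/u\le\Psi_w$ gives $\theta\le\Psi_w(1)\le\Psi_w$. Thus $M_\phi\ge0$ on $[0,1]$. Moreover, $M_\phi\not\equiv0$, since $w$ is not a multiple of $u$. For $g=u$ and for $g=u^p$, it follows that

$$\int g\phi=-|S^{N-1}|\int_0^1g'M_\phi\,dt>0. \tag{5.4}$$

Since $\int u^p\phi=-\theta\int u^{p+1}$, we get $\theta<0$.

If $\lambda\ge0$, the right side of (5.3) is positive, by (5.2) and $\theta<0$.

If $\lambda<0$, use (2.5) to rewrite the right side of (5.3) as

$$\varepsilon\int u^p\phi-2s\lambda\int u\phi .$$

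This is positive by (5.4). So (5.1) holds in all cases. ∎

## 6. Proof of Theorem 1

**Cases (W) and (B).** Let $X_+$ be the cone of nonnegative functions in $X_{\rm rad}$, required in case (W) to be radially nonincreasing as well. Bounded subsets of $X_+$ are precompact in $L^{p+1}$. This follows from Rellich's theorem and, in case (W), the bound $v(r)\le C\|v\|_{L^2}r^{-N/2}$.

The set $\Sigma=\{v\in X_+:\|v\|=1\}$ is closed and path connected. Define

$$T(v)=\frac{G(v^p)}{\|G(v^p)\|},\qquad J(v)=\int v^{p+1}.$$

The map $T$ is continuous from $\Sigma$ to itself. In case (W) this uses the fact that a convolution of nonnegative radially nonincreasing functions is radially nonincreasing. By (F1) and homogeneity, $u\mapsto u/\|u\|$ is a bijection from the radial solutions of (P) onto the fixed points of $T$.

*Every orbit accumulates at a fixed point.* For $v\in\Sigma$ we have $\|G(v^p)\|\ge\langle G(v^p),v\rangle=J(v)$. By convexity,

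$$\begin{aligned}J(Tv)-J(v)&\ge(p+1)\int v^p(Tv-v)\\&=\frac{p+1}2\,\|G(v^p)\|\,\|Tv-v\|^2\ \ge\ \frac{p+1}2\,J(v)\,\|Tv-v\|^2 .\end{aligned}$$

Along an orbit $v_n=T^nv_0$, the values $J(v_n)$ are therefore positive, nondecreasing and bounded, and $\|v_{n+1}-v_n\|\to0$. A subsequence $v_{n_k}$ converges in $L^{p+1}$ to some $v\ne0$. Then $Tv_{n_k}$ converges in $X$. It follows that $v_{n_k}\to v$ in $X$ and $Tv=v$.

*Every fixed point is attracting.* Let $v=u/\|u\|$ be a fixed point. Replacing $v^p$ by $|v|^{p-1}v$ extends $T$ to a $C^1$ map near $v$ in $X_{\rm rad}$. Its derivative is

$$DT(v)=p\,\Pi P,$$

where $\Pi$ is the orthogonal projection onto $u^\perp$ and $P$ is the operator of Section 3. By Theorem 2, $\|DT(v)\|=p/\mu<1$. So $T$ is a contraction on a small ball centered at $v$.

Together, these two facts show that every orbit converges to a fixed point. The basins of attraction are therefore nonempty, disjoint, relatively open sets that cover $\Sigma$. Since $\Sigma$ is connected, there is exactly one fixed point. By (F1), this proves parts 1 and 2. It also shows that the iteration converges to the normalized solution from every starting point in $\Sigma$.

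**Case (C).** Suppose that $u_1\ne u_2$ are solutions. By (F1), they lie in the space $Y$ of radial functions in $C_0(B)$. Define

$$\Phi:Y\times(1,\infty)\to Y,\qquad \Phi(v,\tilde p)=v-G(v_+^{\tilde p}).$$

Both $\Phi$ and $D_v\Phi$ are continuous. The operator

$$D_v\Phi(u_i,p_*)=\mathrm{Id}-p_*\,G(u_i^{p_*-1}\,\cdot\,)$$

is a compact perturbation of the identity. Any element of its kernel lies in $X_{\rm rad}$ and is orthogonal to $u_i$, so it vanishes by Theorem 2. Hence this operator is invertible.

By the implicit function theorem, $\Phi(\cdot,\tilde p)$ has two distinct nonzero zeros for $\tilde p<p_*$ close to $p_*$. They are nonnegative, so by (F1) they solve (P) with exponent $\tilde p$. This contradicts part 2. ∎

## References

1. C. J. Amick, J. F. Toland, *Uniqueness and related analytic properties for the Benjamin–Ono equation — a nonlinear Neumann problem in the plane*, Acta Math. 167 (1991).
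2. B. Barrios, E. Colorado, R. Servadei, F. Soria, *A critical fractional equation with concave–convex power nonlinearities*, Ann. Inst. H. Poincaré C 32 (2015).
3. V. Calvez, J. A. Carrillo, F. Hoffmann, *Uniqueness of stationary states for singular Keller–Segel type models*, Nonlinear Anal. 205 (2021).
4. A. DelaTorre, E. Parini, *Uniqueness of least energy solutions to the fractional Lane–Emden equation in the ball*, arXiv:2310.02228.
5. F. De Marchis, I. Ianni, A. Saldaña, *Asymptotic analysis and uniqueness of positive solutions to slightly subcritical fractional problems in symmetric domains*, arXiv:2611.28503.
6. A. Dieb, I. Ianni, A. Saldaña, *Uniqueness and nondegeneracy for Dirichlet fractional problems in bounded domains via asymptotic methods*, Nonlinear Anal. 236 (2023).
7. M. M. Fall, S. Jarohs, *Overdetermined problems with fractional Laplacian*, ESAIM Control Optim. Calc. Var. 21 (2015).
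8. M. M. Fall, T. Weth, *Nondegeneracy properties and uniqueness of positive solutions to a class of fractional semilinear equations*, Ann. Inst. H. Poincaré C, doi:10.4171/aihpc/172; arXiv:2310.10577.
9. M. M. Fall, T. Weth, *Second radial eigenfunctions to a fractional Dirichlet problem and uniqueness for a semilinear equation*, arXiv:2405.02120.
10. P. Felmer, A. Quaas, J. Tan, *Positive solutions of the nonlinear Schrödinger equation with the fractional Laplacian*, Proc. Roy. Soc. Edinburgh A 142 (2012).
11. P. Felmer, Y. Wang, *Radial symmetry of positive solutions to equations involving the fractional Laplacian*, arXiv:1311.6952.
12. R. Servadei, E. Valdinoci, *The Brezis–Nirenberg result for the fractional Laplacian*, Trans. Amer. Math. Soc. 367 (2015). (Existence in case (C).)
13. R. L. Frank, E. Lenzmann, *Uniqueness of non-linear ground states for fractional Laplacians in $\mathbb R$*, Acta Math. 210 (2013).
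14. R. L. Frank, E. Lenzmann, L. Silvestre, *Uniqueness of radial solutions for the fractional Laplacian*, Comm. Pure Appl. Math. 69 (2016); arXiv:1302.2652.
15. B. Gidas, W.-M. Ni, L. Nirenberg, *Symmetry and related properties via the maximum principle*, Comm. Math. Phys. 68 (1979).
16. S. Jarohs, T. Weth, *Symmetry via antisymmetric maximum principles in nonlocal problems of variable order*, Ann. Mat. Pura Appl. 195 (2016).
17. Y. Jiang, X. Zeng, H. Zhou, *Uniqueness and nondegeneracy of positive solutions for a class of fractional Schrödinger equations in $\mathbb R$*, arXiv:2611.20376.
18. J. Keilson, A. Kester, *Monotone matrices and monotone Markov processes*, Stochastic Process. Appl. 5 (1977).
19. M. K. Kwong, *Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\mathbb R^n$*, Arch. Rational Mech. Anal. 105 (1989).
20. V. I. Petviashvili, *Equation of an extraordinary soliton*, Sov. J. Plasma Phys. 2 (1976).
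21. X. Ros-Oton, J. Serra, *The Dirichlet problem for the fractional Laplacian: regularity up to the boundary*, J. Math. Pures Appl. 101 (2014).
22. X. Ros-Oton, J. Serra, *The Pohozaev identity for the fractional Laplacian*, Arch. Ration. Mech. Anal. 213 (2014); arXiv:1207.5986.
23. *Positive solutions to the nonlinear Choquard equation: symmetry, uniqueness, and nondegeneracy*, preprint, arXiv:2611.05138.
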